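# Near-maximal sign-rank at depth three, and the quantum complexity of AC⁰

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every δ>0 we construct polynomial-size depth-three circuits with threshold degree Ω(n^{1−δ}) and sign-rank exp(Ω(n^{1−δ})). The best previous exponent at depth three was 1/2. At quasipolynomial size we obtain threshold degree Ω(n), sign-rank 2^{Ω(n)}, and a DNF of approximate degree Ω(n). We also show that polynomial-size DNFs can require (1/2−ε)n quantum queries and Ω(n) qubits of communication. Both quantum bounds are optimal, and the first answers a question of Beame and Machmouchi.

## 1. Introduction

Beame and Machmouchi [BM] proved that an AC⁰ function on n bits requires Ω(n/log n) quantum queries. They asked for a linear bound. They also raised the problem that motivated their work: how hard is it to approximate AC⁰ by polynomials?

We use the following measures.

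- The *approximate degree* of a 0/1-valued function is the least degree of a real polynomial within 1/3 of it at every point.
- The *threshold degree* deg±(f) of a ±1-valued function is the least degree of a polynomial p with fp>0 everywhere. It is a lower bound on approximate degree.
- The *sign-rank* rk±(F) of F(x,y) is the least rank of a real matrix with sign pattern F.
- The *discrepancy* disc(F) is the minimum, over input distributions, of the maximum of $|\mathbb E[F\mathbf 1_R]|$ over rectangles R.

### Previous results

**Approximate degree.** Bun and Thaler [BT1] proved a bound of Ω(n^{1−δ}) for AC⁰ circuits whose depth grows with 1/δ. Sherstov [S2] proved the same bound for polynomial-size DNFs. He deduced an Ω(n^{1−δ}) bound on their quantum communication complexity.

**Threshold degree and sign-rank.** At depth two and polynomial size, the maximum threshold degree is n^{1/3} up to a logarithmic factor [MP, KS]. Razborov and Sherstov [RS] proved sign-rank exp(Ω(n^{1/3})) at depth three. Bun and Thaler [BT2] proved threshold degree $\tilde\Omega(\sqrt n)$ at depth three.

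The strongest bounds are those of Sherstov and Wu [SW]: threshold degree $\tilde\Omega(n^{(k-1)/(k+1)})$ at depth k, and sign-rank $\exp(\tilde\Omega(n^{k/(k+1)}))$ at depth 3k. At depth three both exponents are 1/2. To my knowledge, no linear bound on approximate degree, threshold degree or log sign-rank was known at any constant depth, even at quasipolynomial size.

### New results

**Theorem 1.** For every δ>0 there are functions f on {0,1}ⁿ and F on {0,1}ⁿ×{0,1}ⁿ, computed by polynomial-size AND-OR-AND circuits of bottom fan-in O(log n), such that
$$\deg_\pm(f)=\Omega(n^{1-\delta}),\qquad \mathrm{rk}_\pm(F)=2^{\Omega(n^{1-\delta})},\qquad \mathrm{disc}(F)=2^{-\Omega(n^{1-\delta})}.$$

**Theorem 2.**

(a) There are functions f and F, computed by AND-OR-AND circuits of size 2^{polylog n} and bottom fan-in polylog n, such that
$$\deg_\pm(f)\ge(\tfrac12-o(1))n,\qquad \mathrm{rk}_\pm(F)=2^{\Omega(n)},\qquad \mathrm{disc}(F)=2^{-\Omega(n)}.$$

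(b) There is a DNF of width polylog n with approximate degree at least (1/2−o(1))n.

(c) All these functions have polynomial-size circuits of depth O(log log n). For every ε>0 they also have constant-depth circuits of size $2^{O(\log^{1+\varepsilon}n)}$.

**Theorem 3.** For every ε>0 there is a polynomial-size DNF φ of width O(log n) such that, for all large n:

(a) every bounded-error quantum algorithm for φ makes at least (1/2−ε)n queries;

(b) φ(x⊕y), which is also a polynomial-size DNF, has bounded-error quantum communication complexity Ω(n), even with prior entanglement.

Depth three is optimal in Theorems 1 and 2(a). Indeed, a DNF with s terms has threshold degree O(n^{1/3} log s) [KS] and sign-rank at most s+1. The constant 1/2 in Theorem 3(a) is optimal, since n/2+√n queries suffice for every function [vD].

Unbounded-error communication complexity equals log sign-rank up to an additive constant [PS]. Theorem 2(a) therefore separates the second level of the communication polynomial hierarchy from unbounded-error communication by the largest possible gap, polylog n versus Ω(n).

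Theorem 1 also bears on learning. For no fixed δ>0 can all polynomial-size depth-three circuits be represented as halfspaces over a common set of exp(n^{1−δ}) features. The best known distribution-free learning algorithm for these circuits takes time 2^{n−Ω(n)} [CFPS].

**What is not proved.** I do not obtain linear approximate degree at polynomial size and constant depth simultaneously. The constructions use random choices, so the circuits are nonuniform.

### Method and credit

Theorems 1 and 2 follow the strategy of iterated hardness amplification from [BT1, SW, S2]. We iterate a single *monotone* decoding map, so all the iterations collapse into one layer of DNFs. The analysis uses Ambainis's symmetrization [Am] and secret sharing (compare [BIVW]). It also uses V. A. Markov's inequality, in the manner of Aaronson's direct product theorem [Aa].

The difficulty is that a sign-representing polynomial can vary enormously in magnitude, while Markov's inequality gives only additive error bounds. The main new step is a weighted maximum principle. It finds a restriction on which those errors are small relative to the polynomial itself.

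Theorem 3 has an independent proof. It uses planted linear constraints, in the spirit of the k-sum lower bound [BŠ]. Part (a) is a hybrid argument [BBBV] in the Fourier picture of the oracle [Z]. Part (b) combines a local extractor bound (compare [DV]) with the round-by-round argument of [JRS].

Throughout, log is base two. In Sections 2–4, the value +1 means true, and ‖·‖ on functions is the supremum norm.

## 2. Two lemmas on polynomials

Let ℓ be a real number. A function on a product set has *degree at most ℓ* if it is a sum of functions that each depend on at most ℓ coordinates.

Fix a point of the product set, called the *anchor*. Let $x^T$ agree with x on T and with the anchor elsewhere. Put
$$g_S(x)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}g(x^T).$$
Then $g=\sum_S g_S$, and $g_S$ depends only on the coordinates in S. If g has degree at most ℓ, then $g_S=0$ for |S|>ℓ.

**Lemma 4.** Suppose g has n coordinates and degree at most ℓ, where 1≤ℓ≤n. Then for every x,
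$$|g(x)|\le(2en/\ell)^\ell\max_{|T|\le\ell}|g(x^T)|.$$

*Proof.* There are at most $(en/\ell)^\ell$ sets S of size at most ℓ. For each of them, $g_S$ has at most $2^\ell$ terms. ∎

For a vector v of nonnegative integers, let |v| be the sum of its entries. For a polynomial Q and a set Y of its variables, write
$$\Delta_YQ=\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}Q(\mathbf 1_{Y'}).$$
Thus $Q(\mathbf 1_X)=\sum_{Y\subseteq X}\Delta_YQ$.

**Lemma 5.** Let M be a positive integer. Let Q be a polynomial of degree at most ℓ such that $|Q(v)|\le e^{|v|/M}$ for all nonnegative integer vectors v. If |Y|=s≥1, then
$$|\Delta_YQ|\le\left(\frac{41\ell^2}{Ms^2}\right)^s.$$

*Proof.* Let q be a univariate polynomial of degree at most ℓ with |q|≤1 on [0,1]. V. A. Markov's inequality [R] gives
$$|q^{(s)}(0)|\le \frac{2^s\ell^{2s}}{1\cdot3\cdots(2s-1)}.$$
So the degree-s coefficient of q has absolute value at most $(2\ell)^{2s}/(2s)!\le(e\ell/s)^{2s}$.

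Set the variables of Q outside Y to zero, and call the others t₁,…,t_s. Expand
$$Q(t)=\sum_{|\alpha|\le\ell}q_\alpha\prod_i\binom{t_i}{\alpha_i},\qquad\text{so that } q_{(1,\dots,1)}=\Delta_YQ.$$
For ξ∈[0,1]^s, let $R(\xi)=\mathbb E\,Q(t)$, where the $t_i\sim\mathrm{Bin}(M,\xi_i)$ are independent. Then |R|≤e^s. Since $\mathbb E\binom{t_i}{a}=\binom Ma\xi_i^a$, the function R is a polynomial of degree at most ℓ. Its coefficient of ξ₁⋯ξ_s is $M^s\Delta_YQ$.

Let $R_s$ be the homogeneous part of R of degree s. The univariate bound, applied to τ↦R(τξ), gives $|R_s(\xi)|\le e^s(e\ell/s)^{2s}$ on [0,1]^s. The coefficient of ξ₁⋯ξ_s equals $\sum_{\xi\in\{0,1\}^s}(-1)^{s-|\xi|}R_s(\xi)$. The lemma follows because 2e³<41. ∎

## 3. The main construction

### 3.1 A monotone decoder

Let N₀ be a large power of two, and let 𝔽 be the field with N₀² elements. Set c=64 and κ=24. Define
$$U=[N_0]\times[c]\times\mathbb F,\qquad \Sigma=U\cup\{\bot\}.$$
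Elements of U are *tokens*, and the token (j,a,y) belongs to *cell* j. Note that |Σ|≤N₀⁴. We identify a word w∈𝔽^c with the set $\{(a,w_a):a\in[c]\}$.

Let C⊂𝔽^c be a Reed–Solomon code of dimension κ. In a uniformly random word from any coset of C, any κ coordinates are jointly uniform.

**Lemma 6.** There are distinct cosets $C_v$ of C, indexed by v∈Σ, such that every set Y⊆[c]×𝔽 with |Y|≤N₀ contains words from at most |Y| of them.

*Proof.* Choose the cosets independently and uniformly. A fixed set Y of size t≤N₀ contains at most $N_0^c$ words. It therefore contains a word of a given $C_v$ with probability at most $N_0^{c}N_0^{2\kappa-2c}=N_0^{-16}$.

There are at most $N_0^{3t}$ such sets Y, and at most $N_0^{4(t+1)}$ choices of t+1 indices. So the probability of a violation is at most $\sum_{t\ge1}N_0^{-9(t+1)}$. Two cosets coincide with probability at most $N_0^{8}N_0^{-80}$. These probabilities sum to less than 1. ∎

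For X⊆U define
$$D(X)=\{v\in U:\ \{j\}\times w\subseteq X\text{ for some } j\in[N_0]\text{ and }w\in C_v\}.$$
This map has three properties.

- **(D1)** If X and X′ occupy disjoint sets of cells, then D(X∪X′)=D(X)∪D(X′).
- **(D2)** If |X|≤N₀, then |D(X)|≤|X|. This is Lemma 6 applied to each cell.
- **(D3)** If $w\in C_v$, then D({j}×w)={v}∖{⊥}.

### 3.2 Amplification

For a list x∈Σ^N, let set(x)⊆U be the set of tokens that appear in it.

**Definition.** Put ℓ=N/r. A function g:2^U→{±1} is *(N,r,β)-hard* if the following holds. For every B⊆U with |B|≤β and every p:Σ^N→ℝ of degree at most ℓ, some x∈Σ^N satisfies
$$g(B\cup\mathrm{set}(x))\,p(x)\le-r^{-4\ell}\|p\|.$$

**Proposition 7.** There is an absolute constant $r_*\ge512$ with the following property. Let N≤N₀ be a power of two, let $r_*\le r\le N$, and let 0≤β≤N₀/2. If g is $(N/512,\ r^{1.1},\ \beta+Nr^{-1/3})$-hard, then g∘D is (N,r,β)-hard.

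*Proof.* All estimates below hold once r exceeds an absolute constant. Put
$$\ell=\frac Nr\ge1,\qquad N'=\frac N{512},\qquad r'=r^{1.1},\qquad \ell'=\frac{N'}{r'}=\frac{\ell}{512\,r^{0.1}},$$
$$\gamma'=(r')^{-4\ell'},\qquad M=\lceil\sqrt r\,\rceil.$$
We allow ℓ′<1. Fix B and p as in the definition. We may assume ‖p‖=1.

**Step 1: from lists to multiplicities.** By Lemma 4 with anchor ⊥^N, some list x⁰ has at most ℓ entries other than ⊥ and satisfies $|p(x^0)|\ge(2er)^{-\ell}$. Put B₁=B∪set(x⁰). Let N₁≥N/2 be the number of ⊥ entries of x⁰.

For u∈ℕ^U with |u|≤N/2, form a random list x(u) as follows. Keep the other entries of x⁰. Fill those N₁ positions with a uniformly random arrangement of the multiset u, padded with ⊥.

Consider k≤ℓ of these positions, and a pattern on them in which each symbol τ occurs $a_\tau$ times. In falling factorials, the pattern has probability
$$\frac{(N_1-|u|)_{a_\bot}\prod_{\tau\in U}(u_\tau)_{a_\tau}}{(N_1)_k}.$$
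Hence there is a polynomial P of degree at most ℓ with $P(u)=\mathbb E\,p(x(u))$ whenever |u|≤N/2. It satisfies
$$|P(0)|\ge(2er)^{-\ell},\qquad |P(u)|\le\left(\frac{2e\max(|u|,N)}{\ell}\right)^{\ell}\quad\text{for all }u\in\mathbb N^U.\tag{1}$$
The second bound is immediate for |u|≤N/2. For larger u, apply Lemma 4 to P as a function on subsets of the |u| token copies, with the empty subset as anchor.

**Step 2: the maximum principle.** Choose a set W of N′+⌊10ℓ ln r⌋ cells that contain no token of B₁. This is possible because |W|≤N/256 and |B₁|≤N₀/2+ℓ.

A *configuration* σ gives each cell j∈W a state of one of two kinds.

- The cell is *coded*, with a symbol v∈Σ. Its content is then {j}×w for a uniformly random $w\in C_v$, chosen independently of the other cells.
- The cell is *frozen*. Its content is then a specified finite multiset $u_j$ of tokens of cell j, possibly empty.

Let Φ(σ) be the expected value of P at the total content of all the cells. As a function of the cell states, Φ has degree at most ℓ, because each monomial of P involves at most ℓ cells. Define
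$$\mathrm{cost}(\sigma)=\sum_{j\text{ frozen}}\Big(1+\frac{|u_j|}M\Big),\qquad \mathrm{score}(\sigma)=|\Phi(\sigma)|\,e^{-\mathrm{cost}(\sigma)}.$$

When every cell is frozen and empty, Φ equals P(0). Apply Lemma 4 to this configuration, with the anchor in which every cell is coded with ⊥. We obtain a configuration of cost at most ℓ with $|\Phi|\ge(2er)^{-2\ell}$. Its score is at least $r^{-3\ell}$.

A configuration of cost λℓ has at most c|W|+Mλℓ≤(1+λ)N tokens. By (1), its score is at most $(2er(1+\lambda)e^{-\lambda})^\ell$. This is less than $r^{-3\ell}$ when λ≥10 ln r.

Only finitely many configurations have cost at most 10ℓ ln r. The score therefore has a global maximizer $\sigma^*$, and
$$\mathrm{cost}(\sigma^*)\le10\ell\ln r,\qquad|\Phi(\sigma^*)|\ge r^{-3\ell}.\tag{2}$$

At least N′ cells of $\sigma^*$ are coded. Choose N′ of them and call them *free*. For $z\in\Sigma^{N'}$, let $\sigma^*[z]$ be obtained by giving the free cells the symbols z. Put
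$$h(z)=\Phi(\sigma^*[z])/|\Phi(\sigma^*)|.$$
Changing symbols does not change the cost, so maximality gives ‖h‖=1.

**Step 3: h is close to a function of degree ℓ′.** Decompose $h=\sum_Sh_S$ with anchor $\bot^{N'}$. Fix a set S of s>ℓ′ free cells.

For a multiset v of tokens in the cells of S, let $\sigma_v$ be obtained from $\sigma^*[\bot^{N'}]$ by freezing those cells with contents v. Define
$$Q(v)=\frac{\Phi(\sigma_v)}{e^s|\Phi(\sigma^*)|}.$$
This is a polynomial in v of degree at most ℓ. We have $\mathrm{cost}(\sigma_v)=\mathrm{cost}(\sigma^*)+s+|v|/M$. Maximality therefore gives $|Q(v)|\le e^{|v|/M}$, so Lemma 5 applies to Q.

Fix z and T⊆S. Let $X^T$ be the random content of the cells of S under $\sigma^*[z^T]$. It has one token for each pair (j,a)∈S×[c]. For I⊆S×[c], let $X^T_I$ be the corresponding subset of $X^T$. Then $h(z^T)=e^s\,\mathbb E\,Q(\mathbf 1_{X^T})$, and so
$$h_S(z)=e^s\sum_{I\subseteq S\times[c]}\ \sum_{T\subseteq S}(-1)^{|S\setminus T|}\,\mathbb E\,\Delta_{X_I^T}Q.$$

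Suppose I has at most κ elements in some cell j∈S. Then the distribution of $X_I^T$ does not depend on whether j∈T, and the inner sum vanishes.

Every remaining I has |I|>κs>ℓ′. Also,
$$\frac{41\ell^2}{M\ell'^2}\le41\cdot512^2\,r^{-0.3}\le r^{-1/4}.$$
Lemma 5 thus bounds each remaining term by $r^{-|I|/4}\le r^{-6s}$. Hence $\|h_S\|\le(2^{c+1}e\,r^{-6})^s$.

There are at most $(eN'/s)^s\le(er^{1.1})^s$ sets S of size s. Put $\tilde h=\sum_{|S|\le\ell'}h_S$, which has degree at most ℓ′. Then
$$\|h-\tilde h\|\le\sum_{s>\ell'}\big(2^{c+1}e^2r^{-4.9}\big)^s\le\sum_{s>\ell'}\Big(\frac{(r')^{-4}}8\Big)^s\le\frac{\gamma'}4.\tag{3}$$
The last inequality uses that every index satisfies s≥max(1,ℓ′).

**Step 4: decoding.** Let X₀ consist of B₁ and all tokens in the frozen cells of $\sigma^*$. By (2),
$$|X_0|\le\beta+\ell+10M\ell\ln r\le N_0.$$
Let B′ consist of D(X₀) together with the symbols, other than ⊥, of the coded cells that are not free. By (D2),
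$$|B'|\le\beta+\ell+10(M+1)\ell\ln r\le\beta+Nr^{-1/3}.$$

The total content of $\sigma^*[z]$ has size at most N/4+10Mℓ ln r≤N/2. So $\Phi(\sigma^*[z])$ is an average of actual values p(x). By (D1) and (D3), every list x in that average satisfies
$$D(B\cup\mathrm{set}(x))=B'\cup\mathrm{set}(z).\tag{4}$$

By (3), $\|\tilde h\|\ge3/4$. Since g is hard, some z satisfies $g(B'\cup\mathrm{set}(z))\,\tilde h(z)\le-3\gamma'/4$. By (3) again, $g(B'\cup\mathrm{set}(z))\,h(z)\le-\gamma'/2$. Now (2) and (4) give a list x with
$$g\big(D(B\cup\mathrm{set}(x))\big)\,p(x)\le-\tfrac12\gamma' r^{-3\ell}\le-r^{-4\ell}.$$
The last step holds because γ′ and 1/2 are both at least $r^{-\ell/2}$. ∎

### 3.3 Iteration

**Proposition 8.** Let N₀ be a sufficiently large power of two, and let $(\log N_0)^{200}\le r_0\le N_0$. Put
$$\ell=N_0/r_0,\qquad \gamma=r_0^{-4\ell},\qquad \Lambda=\log N_0/\log r_0.$$
There is a function $G:\Sigma^{N_0}\to\{\pm1\}$ with the following properties.

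(i) G is an AND of at most N₀ functions $G_v$. Each $G_v$ is an OR of conjunctions of at most 64Λ⁴⁴ conditions of the form $x_i=\tau$.

(ii) Every p of degree at most ℓ satisfies $\min_xG(x)p(x)\le-\gamma\|p\|$.

*Proof.* Define
$$N_i=N_0/512^i,\qquad r_i=r_0^{1.1^i},\qquad \beta_i=\sum_{j<i}N_jr_j^{-1/3}.$$
Let L be the least index with $r_L>N_L$. Since $r_{L-1}\le N_0$, we have $1.1^{L-1}\le\Lambda$. Hence $512^L\le512\Lambda^{66}$ and $c^L\le64\Lambda^{44}$.

The number $N_L$ is a positive integer, since $N_{L-1}\ge r_0\ge512$. For large N₀,
$$\beta_L\le 2N_0(\log N_0)^{-200/3}<\frac{N_0}{512(\log N_0)^{66}}\le N_L.$$

Choose Z⊆U of size $N_L$, and let g(X)=+1 exactly when Z⊆X. This g is $(N_L,r_L,\beta_L)$-hard. Indeed, a function of degree less than 1 is constant, while g(B∪set(x)) takes both signs whenever $|B|<N_L$.

Applying Proposition 7 L times shows that $g\circ D^L$ is (N₀,r₀,0)-hard. So $G(x)=g(D^L(\mathrm{set}(x)))$ satisfies (ii).

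The event v∈D(X) is a monotone DNF of width c in the membership bits of X. Hence $v\in D^L(X)$ is a monotone DNF of width at most $c^L$. Finally, τ∈set(x) is the OR of the conditions $x_i=\tau$. Taking $G_v$ to be the event $v\in D^L(\mathrm{set}(x))$, for v∈Z, gives (i). ∎

## 4. Proofs of Theorems 1 and 2

### 4.1 A smooth dual witness

Put b=4 log N₀ and w=bN₀. Fix a surjection from 𝔽₂^b onto Σ. We now regard G as a function on 𝔽₂^w, divided into N₀ *blocks* of b bits, and we measure degree in blocks.

Property (ii) still holds. To see this, choose a right inverse of the surjection in each block, so that the image contains a maximizer of |p|. Then restrict p to that image.

Write $\chi_\alpha(y)=(-1)^{\alpha\cdot y}$. Let V(y) be the vector with entries $G(y)\chi_\alpha(y)$, where α ranges over vectors with at most ℓ nonzero blocks.

The point $-\gamma\,\mathbb E_yV(y)$ lies in the convex hull of the vectors V(y). Otherwise, a separating hyperplane would give a p of degree at most ℓ with
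$$G(y)p(y)>-\gamma\,\mathbb E[Gp]\ge-\gamma\|p\|\quad\text{for all }y,$$
contrary to (ii).

So there is a function ν≥0 of mean 1 with $\mathbb E[(\nu+\gamma)V]=0$. Put μ=(ν+γ)/(1+γ). Then
$$\mathbb E\mu=1,\qquad\mu\ge\gamma/2,\qquad\widehat{G\mu}(\alpha)=0\ \text{ if }\alpha\text{ has at most }\ell\text{ nonzero blocks}.\tag{5}$$

The next lemma combines a linear encoding with the pattern matrix method [S1, RS].

**Lemma 9.** Let A:𝔽₂ⁿ→𝔽₂^w be a surjective linear map. Suppose $|A^{\mathsf T}\alpha|>d$ whenever α has more than ℓ nonzero blocks, and suppose $\gamma\ge2^{-d/4}$. Put f=G∘A. For x∈({0,1}²)ⁿ and $y=(a_i,e_i)_{i\le n}\in(\{1,2\}\times\{0,1\})^n$, put
$$F(x,y)=f(z),\qquad\text{where } z_i=x_{i,a_i}\oplus e_i.$$
Then deg±(f)>d, $\mathrm{disc}(F)\le2^{-d/2}$, and $\mathrm{rk}_\pm(F)\ge2^{d/4-1}$.

*Proof.* Let ψ=(Gμ)∘A. By (5), ψ has the sign of f, satisfies $\mathbb E|\psi|=1$ and |ψ|≥γ/2, and has no Fourier coefficient of degree at most d. It is thus orthogonal to all polynomials of degree at most d, which gives deg±(f)>d.

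Let Ψ be the 4ⁿ×4ⁿ matrix with entries ψ(z(x,y)). Let J be the 4×4 all-ones matrix, and let H be the 4×4 matrix with entries $(-1)^{x_a+e}$. Then
$$\Psi=\sum_{|S|>d}\hat\psi(S)\bigotimes_{i=1}^n K_{S,i},$$
where $K_{S,i}=H$ for i∈S and $K_{S,i}=J$ otherwise.

The rows and columns of H sum to zero. So distinct summands have orthogonal row spaces and orthogonal column spaces. The spectral norms of J and H are 4 and √8, and $|\hat\psi(S)|\le1$. Therefore $\|\Psi\|_{\rm op}\le4^n2^{-d/2}$.

Under the distribution |Ψ|/16ⁿ, every rectangle has discrepancy at most $4^n\|\Psi\|_{\rm op}/16^n\le2^{-d/2}$.

The generalized Forster bound [F+] states that every matrix with the sign pattern of a real K×K matrix Ψ has rank at least $K\min|\Psi_{xy}|/\|\Psi\|_{\rm op}$. Here this is at least $(\gamma/2)2^{d/2}\ge2^{d/4-1}$. ∎

Each $z_i$ depends on four bits. A conjunction of width k in z therefore becomes a DNF of width 4k with at most 16^k terms. So F inherits the circuit bounds proved below for f. Its input length of 2n bits per player affects only constants.

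### 4.2 Proof of Theorem 1

We may assume δ≤1/4. Take $r_0=N_0^\delta$, so that Λ=1/δ. Put n=10bN₀ and d=bℓ. Then d=Ω(n^{1−δ}) and $\gamma=2^{-\delta d}\ge2^{-d/4}$. Other input lengths are handled by padding.

The Gilbert–Varshamov bound gives a binary linear code of dimension b, length 10b and distance at least b. Let A be block diagonal, with a generator matrix of this code in each block. The hypotheses of Lemma 9 then hold.

Each conjunction in Proposition 8(i) now depends on $O_\delta(1)$ blocks of 10b bits. Expanding it over assignments to those blocks writes each $G_v\circ A$ as a polynomial-size DNF of width $O_\delta(\log n)$. ∎

### 4.3 Proof of Theorem 2

Given n, let N₀ be the largest power of two with w=bN₀≤n/log n. Take $r_0=(\log N_0)^{200}$. Then ℓ=n/polylog n and log(1/γ)=o(n). Put ℓ₁=ℓ/log²n and n₁=n−w.

Let $A=[I_w\mid A_1]$. Here A₁ is a w×n₁ matrix whose entries are independently 1 with probability ρ=(ln n)/ℓ₁. With high probability, every row of A has weight at most 2ρn+1=polylog n.

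If |α|>ℓ₁, the entries of $A_1^{\mathsf T}\alpha$ are independent, and each is 1 with probability
$$\tfrac12\big(1-(1-2\rho)^{|\alpha|}\big)\ge\tfrac12-n^{-2}.$$
Put $d=(\tfrac12-n^{-2}-\sqrt{w/n_1})\,n_1=(\tfrac12-o(1))n$. Hoeffding's inequality gives $\Pr[|A_1^{\mathsf T}\alpha|\le d]\le e^{-2w}$. By a union bound over the $2^w$ vectors α, we can fix A with rows of weight polylog n such that
$$|A^{\mathsf T}\alpha|>d\quad\text{whenever }\alpha\text{ has more than }\ell_1\text{ nonzero blocks}.\tag{6}$$

**(a)** Lemma 9 applies. Since Λ≤log n, each conjunction in Proposition 8(i) depends on polylog n input bits. So each $G_v\circ A$ is a DNF of width polylog n.

**(b)** Regard the $G_v$ as 0/1-valued. Suppose every $G_v\circ A$ has a 1/3-approximation $q_v$ of degree at most d. Then $y\mapsto\mathbb E[q_v(x)\mid Ax=y]$ is a 1/3-approximation of $G_v$. Its Fourier coefficient at α is $\hat q_v(A^{\mathsf T}\alpha)$. By (6), it has degree at most ℓ₁ in blocks.

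Standard error reduction, by composition with a univariate polynomial of degree O(log n), lowers the error to 1/(3N₀). Sum these approximations and subtract |Z|−1/2. The result sign-represents G and has degree O(ℓ₁ log n)≤ℓ. This contradicts (ii).

**(c)** Parities of polylog n bits are in AC⁰. Hence Ax, and the membership vector of the token set it describes, are computable in AC⁰. Each output bit of $D^t$ is a DNF with at most $(|U|+1)^{c^t}$ terms, and L=O(log log n). Compute $D^L$ in groups of at most t iterations.

Taking t=1 gives polynomial size and depth O(log log n). Taking t=⌊(ε/6) log log n⌋ gives constant depth and size $2^{O(\log^{1+\varepsilon}n)}$. ∎

## 5. Proof of Theorem 3

The notation in this section is independent of the earlier sections.

### 5.1 The formula

Fix 0<ε<1/2. Put m=n⁸, b=⌈log m⌉+4, k=Kb and h=⌊n/k⌋, where K is a large integer depending only on ε. We use n′=hk=n−O(log n) variables, arranged in k groups of size h. Since ε is arbitrary, it suffices for part (a) to prove the bound (1/2−ε)n′.

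For each j∈[m], independently choose a b×n′ matrix $H_j$ over 𝔽₂ as follows. Pick one uniformly random position in each group. Then choose the rows independently and uniformly among the vectors supported on these k positions. Let $V_j$ be the row space of $H_j$.

Call α *j-safe* if |α+v|>|α|+2 for every nonzero $v\in V_j$.

**Lemma 10.** With probability 1−o(1), both of the following hold.

- **(P1)** For any set of at most h/2 indices j, all the rows of the corresponding matrices are jointly linearly independent.
- **(P2)** Every α with |α|≤(1/2−ε)n′ is j-safe for all but at most n indices j.

*Proof.* Fix a nonzero y∈𝔽₂^b. Independently in each group, the vector $H_j^{\mathsf T}y$ is zero with probability 1/2 and is otherwise a uniformly random unit vector.

(P1) Consider a sum of s≤h/2 independent such vectors. By Fourier inversion, it vanishes in a given group with probability $\mathbb E_{\xi\in\mathbb F_2^h}(1-|\xi|/h)^s$. This equals $\mathbb E\,2^{-R}$, where R is the number of distinct values among s uniform samples from [h]. Each sample is new with conditional probability at least 1/2, so $\mathbb E\,2^{-R}\le(3/4)^s$. Hence (P1) fails with probability at most
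$$\sum_{s\ge1}\big(m2^b(3/4)^k\big)^s=o(1).$$

(P2) Fix α with |α|≤(1/2−ε)n′. The quantity $|\alpha+H_j^{\mathsf T}y|-|\alpha|$ is a sum of k independent variables in [−1,1]. Its mean is k/2−|α|/h≥εk. By Hoeffding's inequality, α fails to be j-safe with probability at most $2^be^{-\varepsilon^2k/8}\le1/(4m)$.

These events are independent over j. So α fails for n or more indices with probability at most 4^{−n}. A union bound over α completes the proof. ∎

Fix matrices satisfying (P1) and (P2). Define
$$\varphi(x)=1\iff H_jx=0\text{ for some }j\in[m].$$
This is a DNF of width k with at most m2^k terms. Likewise, φ(x⊕y) is a DNF of width 2k with at most m4^k terms.

A uniform input satisfies φ with probability at most $m2^{-b}\le1/16$. So a procedure with error at most 1/3 accepts a uniform input with probability less than 0.4.

### 5.2 Query complexity

Suppose an algorithm computes φ with T≤(1/2−ε)n′ queries. Let $\psi_t(x)$ be its state after t queries, viewed as a vector-valued function of x.

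We have $\psi_{t+1}=W_t\psi_t$, where $W_t$ acts by a unitary at each x. It moves Fourier support by Hamming distance at most one. In particular, $\psi_t$ has Fourier support on vectors of weight at most t.

Let ‖·‖ and $\|\cdot\|_j$ be the L² norms for x uniform on the cube and on $\ker H_j$, respectively. Call α *j-minimal* if it is the unique lightest element of $\alpha+V_j$. Distinct j-minimal vectors lie in distinct cosets of $V_j$, so their characters are orthonormal on $\ker H_j$. The two norms therefore agree on functions whose Fourier support is j-minimal. Note that every vector within distance one of a j-safe vector is j-minimal.

Fix j, and let Γ be the projection onto the j-safe frequencies. Put
$$e_t=\|\psi_t-\Gamma\psi_t\|,\qquad e'_t=\|\psi_t-\Gamma\psi_t\|_j.$$
By (P2) and Parseval's identity, $\mathbb E_je_t^2\le n/m$. Now write
$$\psi_{t+1}-\Gamma\psi_{t+1}=W_t(\psi_t-\Gamma\psi_t)+(W_t\Gamma\psi_t-\Gamma\psi_{t+1}).$$
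The last bracket has j-minimal Fourier support, and its norm on the cube is at most $e_t+e_{t+1}$. So $e'_{t+1}\le e'_t+e_t+e_{t+1}$. Since ψ₀ is constant, $e'_0=e_0$. It follows that $e'_T\le2\sum_{t\le T}e_t$.

Let Π be the accepting projector. The two norms agree on $\Pi\Gamma\psi_T$, so
$$\big|\,\|\Pi\psi_T\|_j-\|\Pi\psi_T\|\,\big|\le e'_T+e_T\le3\sum_{t\le T}e_t.$$
The average of the right side over j is $O(n\sqrt{n/m})=o(1)$. But $\|\Pi\psi_T\|_j^2\ge2/3$ for every j, while $\|\Pi\psi_T\|^2<0.4$. This contradiction proves (a).

### 5.3 Communication complexity

At a constant-factor cost, we put the protocol in the following standard form. The players share a pure state. In each of T steps, a prescribed player applies a unitary controlled by that player's input and sends one qubit. At the end, Bob measures to obtain the answer.

Let q be the largest even integer not exceeding h/2. Suppose T≤(q/2) log n. This bound is Θ(n) and is at most n. We derive a contradiction.

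Run the protocol with both input registers in uniform superposition, and let $\Psi_t$ be the state after t steps. For j∈[m] and s∈𝔽₂^b, define three variants:

- in $\Psi_t^{s*}$, Alice's initial superposition is restricted to $H_jx=s$;
- in $\Psi_t^{*s}$, Bob's is restricted to $H_jy=s$;
- in $\Psi_t^{ss}$, both are restricted.

**Lemma 11.** Fix t. Let ρ and $\rho^{j,s}$ be Bob's reduced states in $\Psi_t$ and $\Psi_t^{s*}$. Then
$$\mathbb E_{j,s}\|\rho^{j,s}-\rho\|_1\le2n^{-5/2}.$$
The same bound holds with the players exchanged.

*Proof.* Let $\rho_x$ be Bob's state when Alice's input is x. Her input register is used only as a control, so ρ and $\rho^{j,s}$ are the corresponding averages of the $\rho_x$.

There is a state σ, independent of x, with $\rho_x\preceq4^T\sigma$ for all x. This follows by induction on the steps. Bob's initial state is independent of x, and his own operations preserve such a bound. Receiving a qubit E multiplies the factor by at most 4, because averaging over the four Pauli operators on E gives $\rho_{EB}\preceq4\,(I/2)\otimes\rho_B$.

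Let $O_j(s)$ be the sign of the Hermitian operator $\rho^{j,s}-\rho$. Put
$$Z_j(x)=\tfrac12\big(O_j(H_jx)-\mathbb E_sO_j(s)\big),\qquad Z(x)=\mathbb E_jZ_j(x).$$
Each $Z_j$ has mean zero and operator norm at most 1. The quantity in the lemma equals $2\,\mathbb E_x\mathrm{tr}(\rho_xZ(x))$. Since q is even, Jensen's inequality gives
$$\big(\mathbb E_x\mathrm{tr}(\rho_xZ(x))\big)^q\le\mathbb E_x\mathrm{tr}(\rho_xZ(x)^q)\le4^T\|\mathbb E_xZ(x)^q\|_{\rm op}.$$

Expand $Z^q$ as an average of products $Z_{j_1}\cdots Z_{j_q}$. By (P1), the values $H_jx$ for the distinct indices in one product are independent. So a product has mean zero if some index occurs in it exactly once.

Every other index sequence has at most q/2 distinct entries. The fraction of such sequences is at most
$$\binom m{q/2}\Big(\frac q{2m}\Big)^q\le\Big(\frac{eq}{2m}\Big)^{q/2}\le\Big(\frac nm\Big)^{q/2}.$$
The quantity in the lemma is therefore at most $2\cdot4^{T/q}\sqrt{n/m}\le2n^{-5/2}$. ∎

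By Uhlmann's theorem and the Fuchs–van de Graaf inequality, purifications of two states ρ and ρ′ can be brought within distance $\|\rho-\rho'\|_1^{1/2}$ by a unitary on the purifying registers.

So for each j, s and t there are unitaries $A_t$ and $B_t$, on the registers held at time t by Alice and by Bob respectively, such that
$$a_t=\|\Psi_t^{s*}-A_t\Psi_t\|\qquad\text{and}\qquad a'_t=\|\Psi_t^{*s}-B_t\Psi_t\|$$
both have average O(n^{−5/4}) over j and s.

Put $\Delta_t=\|\Psi_t^{ss}-A_tB_t\Psi_t\|$. At time zero, choose the unitaries to act only on the input registers, so that $a_0=a'_0=\Delta_0=0$.

Suppose that in step t+1 Alice applies a unitary W and sends a qubit. Then $B_t$ commutes with both W and $A_{t+1}$. Writing each error as a subscript,
$$\begin{aligned}
\Psi_{t+1}^{ss}&\approx_{\Delta_t}WB_tA_t\Psi_t\ \approx_{a_t}\ B_t\Psi_{t+1}^{s*}\ \approx_{a_{t+1}}\ B_tA_{t+1}\Psi_{t+1}\\
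&=A_{t+1}WB_t\Psi_t\ \approx_{a'_t}\ A_{t+1}\Psi_{t+1}^{*s}\ \approx_{a'_{t+1}}\ A_{t+1}B_{t+1}\Psi_{t+1}.
\end{aligned}$$
Hence $\Delta_{t+1}\le\Delta_t+a_t+a_{t+1}+a'_t+a'_{t+1}$. Bob's steps are symmetric. Since T≤n,
$$\mathbb E_{j,s}\|\Psi_T^{ss}-A_T\Psi_T^{*s}\|\le\mathbb E_{j,s}(\Delta_T+a'_T)=O(n^{-1/4}).$$

The unitary $A_T$ does not affect Bob's measurement. So his average acceptance probabilities on $\Psi_T^{ss}$ and $\Psi_T^{*s}$ differ by o(1).

Every input pair in $\Psi_T^{ss}$ satisfies $H_j(x\oplus y)=0$, so the first probability is at least 2/3. Averaged over s, the inputs in $\Psi_T^{*s}$ are uniform, so the second is less than 0.4. This contradiction proves (b). ∎
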